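\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Ground state energy of many bosons with point interactions in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground state energy $E_N$ of $N$ bosons in the plane with pairwise point interactions of binding energy $B$. We prove that
$\log(|E_N|/B)=8\pi N/\|Q\|_2^2+O(\log^3N)$,
where $Q$ is the ground state of the cubic scalar field equation. This confirms the growth rate $8.567^N$ predicted by Hammer and Son. The proof uses dilations, together with the free parameter in the splitting into regular and singular parts, to reduce the problem to a sharp many-body Gagliardo--Nirenberg inequality. We also obtain the double exponential growth rate of the moments of the critical two-dimensional stochastic heat flow.
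\end{abstract}

\maketitle

\section{Introduction}

We consider $N\ge2$ bosons in $\R^2$ with $\delta$-interaction, formally described by
\begin{equation}\label{formal}
H_N=-\sum_{j=1}^N\Delta_{x_j}-g\sum_{i<j}\delta(x_i-x_j).
\end{equation}
The coupling $g$ must be renormalized. After this is done, $H_N$ depends only on the binding energy $B>0$ of two particles (see \eqref{form} below). The operator models cold atoms confined to a plane, and its semigroup gives the moments of the critical two-dimensional stochastic heat flow \cite{CSZ,GQT}.

The one-centre problem is classical \cite{AGHH}, and its nonlinear version has been studied in \cite{ABCT,FGI,PW,PW2}. The operator $H_N$ was constructed by Dell'Antonio, Figari and Teta \cite{DFT}; see also \cite{DR,GH,GQT}. It is bounded from below, and we denote the bottom of its spectrum by $E_N$. Rajeev \cite{R} predicted that $|E_N|$ grows exponentially in $N$. Hammer and Son \cite{HS} predicted that the particles form a droplet whose binding energy grows like $8.567^N$, and this agrees with numerical computations \cite{BP}.

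The rigorous results are much weaker. The proofs of semiboundedness estimate the interactions between pairs one at a time, which leads to $|E_N|\le Be^{CN^2}$. In the other direction, Ganguly and Nam \cite{GN} bounded the $N$-th moment of the stochastic heat flow from below by $\exp(e^{cN})$ for some $c>0$. For regular attractive potentials with subcritical coupling, stability and the mean field limit were proved in \cite{LNR,NR,JV}, but these works do not reach point interactions. To our knowledge, the growth rate of $|E_N|$ has not been determined before. Our aim is to determine it, with a polylogarithmic error in the exponent.

We recall the definition of $H_N$ in momentum space. For $p=(p_1,\dots,p_N)\in\R^{2N}$ and a pair $\sigma=\{i,j\}$, let
\[
k_\sigma=\frac{p_i-p_j}2,\qquad P_\sigma=p_i+p_j,\qquad z_\sigma=\big(P_\sigma,(p_l)_{l\notin\sigma}\big).
\]
Then $dp=dk_\sigma\,dz_\sigma$ and
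\[
T:=\sum_{l=1}^N|p_l|^2=2|k_\sigma|^2+T_\sigma,\qquad
T_\sigma:=\frac{|P_\sigma|^2}2+\sum_{l\notin\sigma}|p_l|^2 .
\]
A \emph{charge} is a family $q=(q_\sigma)$ with $q_\sigma=q_0(z_\sigma)$, where $q_0$ is symmetric in its last $N-2$ variables and $\int\log(2+T_\sigma)|q_\sigma|^2dz_\sigma<\infty$. We write $\|q\|^2=\sum_\sigma\|q_\sigma\|_2^2$. The energy space consists of the symmetric functions
\begin{equation}\label{dec}
\Psi=\Phi_\lambda+\cG_\lambda q,\qquad
\cG_\lambda q:=\frac1{2\pi}\,\frac{\sum_\sigma q_\sigma}{T+\lambda},\qquad \int(1+T)|\Phi_\lambda|^2dp<\infty,
\end{equation}
where $\lambda>0$. The quadratic form $\cF$ of $H_N$ is given by
\begin{equation}\label{form}
\cF(\Psi)+\lambda\|\Psi\|_2^2=\int(T+\lambda)|\Phi_\lambda|^2dp+\Gamma_\lambda(q),
\end{equation}
with
\begin{equation}\label{Gamma}
\Gamma_\lambda(q):=\frac1{8\pi}\sum_\sigma\int\log\frac{T_\sigma+\lambda}{B}\,|q_\sigma|^2dz_\sigma
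-\frac1{4\pi^2}\sum_{\sigma\ne\tau}\int\frac{q_\sigma\overline{q_\tau}}{T+\lambda}\,dp .
\end{equation}
In particular $E_2=-B$.

The growth rate comes from the scalar field equation
\begin{equation}\label{Q}
-\Delta Q+Q=Q^3\quad\text{in }\R^2 .
\end{equation}
Let $Q\in H^1(\R^2)$ be its unique positive radial solution \cite{K}, and set
\[
M:=\|Q\|_2^2\approx11.70,\qquad c_*:=\frac{8\pi}{M},\qquad\text{so that}\quad e^{c_*}\approx8.567 .
\]
Our main result reads as follows.

\begin{theorem}\label{main}
There exists $C>0$ such that, for all $N\ge2$ and $B>0$,
\[
\frac{1}{CN}\,e^{c_*N}\le-\frac{E_N}{B}\le e^{c_*N+C\log^3N}.
\]
In particular, $|E_N|^{1/N}\to e^{c_*}$ as $N\to\infty$.
\end{theorem}

The second result concerns the semigroup, in position space, at a fixed time.

\begin{theorem}\label{main2}
Let $t,B>0$. Let $\varphi\in L^2(\R^2)$ be non-negative and bounded from below by a positive constant on some disc. Then, as $N\to\infty$,
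\[
\log\log\big\langle\varphi^{\otimes N},e^{-tH_N}\varphi^{\otimes N}\big\rangle=c_*N+O(\log^3N).
\]
\end{theorem}

By \cite{GQT,CSZ}, the scalar product above is the $N$-th moment of the critical stochastic heat flow at time $2t$, tested against $\varphi$ in both variables, with $B$ determined by the parameter of the flow. Hence these moments grow like $\exp(e^{c_*N+o(N)})$.

\begin{remark}\rm
The prediction in \cite{HS} also includes the convergence $E_{N+1}/E_N\to e^{c_*}$. We do not prove this, nor do we identify the prefactor of $e^{c_*N}$. Theorem \ref{main} does show that the geometric mean of $E_{n+1}/E_n$ over $N\le n<N+\ell$ tends to $e^{c_*}$ whenever $\log^3N\ll\ell\le N$.
\end{remark}

Let us outline the proof. The scaling structure resembles that of the one-centre problem treated by Pomponio and Watanabe \cite{PW}. There the parameter $\lambda$ is free, and a dilation only shifts $\lambda$ and the strength of the interaction. One can therefore regard the scale as an additional variable, and choose the parameter according to the function at hand.

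In our setting, a dilation affects \eqref{Gamma} only through the logarithm, so $\log(|E_N|/B)$ is controlled by the best constant in a scale invariant trace inequality. We test that inequality with weights whose parameter, $T_\sigma/N$, depends on the configuration. This already gives $|E_N|\le Be^{CN}$. For the sharp constant we localize in the scale variable $\log T$ and dilate each piece to the region $T\sim N$.

At that scale we freeze all particles but one, a trick which goes back to L\'evy-Leblond \cite{LL} (see also \cite{L}). In its usual form this produces an error as large as the main term, because the frozen particles interact with themselves. We remove the error by combining three facts: the potential they generate is $O(\log N)$ with high probability, the Gagliardo--Nirenberg inequality is stable, and the functions involved are non-negative in momentum space. The same argument leaves a part of the kinetic energy of the fast particles unused, and this part pays for the localization.

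The plan of the paper is the following. Section \ref{s2} collects the properties of $\cF$ and two trace estimates. Section \ref{s3} contains the one-body inequalities related to \eqref{Q}. In Section \ref{s4} we prove the many-body inequality, and in Section \ref{s5} we deduce Theorems \ref{main} and \ref{main2}.

\section{Functional setting}\label{s2}

Throughout, $L:=\log N$ and the Fourier transform is unitary. The letters $c,C$ denote positive constants independent of $N$. We rely on the following known facts.

\begin{proposition}[\cite{DFT,GH,GQT}]\label{known}
The energy space, the charge of $\Psi$ and the value $\cF(\Psi)$ do not depend on $\lambda$. The form $\cF$ is closed and bounded from below. The associated operator $H_N$ is a norm resolvent limit of Schr\"odinger operators with regular pair potentials. In particular, $e^{-tH_N}$ preserves positivity in position space.
\end{proposition}

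From \eqref{form}, taking $\Phi_\lambda=0$ for the ``only if'' part, we see that
\begin{equation}\label{criterion}
E_N\ge-\lambda\quad\Longleftrightarrow\quad\Gamma_\lambda(q)\ge0\ \text{ for every charge }q .
\end{equation}
Next let $\Psi^\theta(p)=e^{-N\theta}\Psi(e^{-\theta}p)$. This unitary map sends \eqref{dec} to a decomposition with parameter $e^{2\theta}\lambda$ and charge $e^{(2-N)\theta}q_\sigma(e^{-\theta}\cdot)$. Displaying the dependence on $B$, we obtain
\begin{equation}\label{scaling}
\cF_{e^{2\theta}B}(\Psi^\theta)=e^{2\theta}\cF_B(\Psi),\qquad\text{hence}\qquad E_N(B)=B\,E_N(1).
\end{equation}

We define the trace
\[
(\gamma_\sigma\Psi)(z_\sigma):=\frac1{2\pi}\int_{\R^2}\Psi\,dk_\sigma .
\]
In position space it is the restriction to $\{x_i=x_j\}$. Let $\chi_\sigma:=\one\{T\le N^4T_\sigma\}$ and
\[
W(\Psi):=\sum_\sigma\|\gamma_\sigma(\chi_\sigma\Psi)\|_2^2,\qquad
\kappa_N:=\sup\frac{W(\Psi)}{\int T\Psi^2dp},
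\]
where the supremum is over symmetric $\Psi\ge0$ with $0<\int T\Psi^2dp<\infty$. For $R\ge1$ we also put
\[
\varepsilon_\sigma:=\Big(1-\frac{T_\sigma}{T}\Big)^2=\frac{4|k_\sigma|^4}{T^2},\qquad
T^{R}:=\sum_{j=1}^N|p_j|^2\,\one\{|p_j|^2>R^2T/N\}.
\]
Thus $T^R$ is the kinetic energy of the particles that are much faster than the average. Finally, for $\sigma=\{i,j\}$,
\begin{equation}\label{fast}
T\ge8T_\sigma\quad\Longrightarrow\quad |k_\sigma|^2,\ |p_i|^2,\ |p_j|^2\ge T/8 .
\end{equation}
Indeed, in this case $|k_\sigma|^2\ge7T/16$ and $|P_\sigma|^2\le T/4$.

The weights in the next proof are related to the second moment estimates used in \cite{LNR}.

\begin{lemma}\label{trace}
For $\Psi\ge0$ and $R\ge1$, the following estimates hold:
\begin{enumerate}
\item[(i)] $W(\Psi)\le CN\int T\Psi^2dp$, and hence $\kappa_N\le CN$;
\item[(ii)] $\sum_\sigma\|\gamma_\sigma(\chi_\sigma\varepsilon_\sigma\Psi)\|_2^2\le CL\int\big(T^R+R^4N^{-2}T\big)\Psi^2dp$.
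\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma=\{i,j\}$ let $\mu=T_\sigma/N$, which does not depend on $k_\sigma$, and let
\[
a_\sigma=(|p_i|^2+\mu)(|p_j|^2+\mu).
\]
For any $h\ge0$, the Schwarz inequality gives
\begin{equation}\label{CS}
\Big(\int\chi_\sigma h\Psi\,dk_\sigma\Big)^2\le\int\chi_\sigma h\frac{T}{a_\sigma}\,dk_\sigma\ \int h\frac{a_\sigma}{T}\Psi^2\,dk_\sigma .
\end{equation}

(i) Take $h=1$. We have $\int a_\sigma^{-1}dk_\sigma\le\int(|k|^2+\mu)^{-2}dk=\pi/\mu$. So the region $T\le8T_\sigma$ contributes at most $8\pi N$ to the first factor in \eqref{CS}. By \eqref{fast}, the region $8T_\sigma<T\le N^4T_\sigma$ contributes at most $64\int\chi_\sigma T^{-1}dk_\sigma=128\pi L$. Moreover
\[
\sum_\sigma a_\sigma\le\frac12\Big(\sum_l(|p_l|^2+T/N)\Big)^2=2T^2 .
\]
Integrating \eqref{CS} in $z_\sigma$ and summing over $\sigma$, we get (i).

(ii) Take $h=\varepsilon_\sigma$. Since $\varepsilon_\sigma T\le2|k_\sigma|^2\le2\max\{|p_i|^2,|p_j|^2\}$, we have
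\[
\frac{\varepsilon_\sigma T}{a_\sigma}\le\frac2{|p_i|^2+\mu}+\frac2{|p_j|^2+\mu}.
\]
On the support of $\chi_\sigma$ one has $|p_i|^2,|p_j|^2\le N^5\mu$. Hence the first factor in \eqref{CS} is at most $4\pi\log(1+N^5)$. Next, $\varepsilon_\sigma\le2(|p_i|^4+|p_j|^4)/T^2$, and therefore
\[
\sum_\sigma\frac{\varepsilon_\sigma a_\sigma}{T}\le\frac4{T^2}\sum_i|p_i|^4\Big(|p_i|^2+\frac TN\Big)\le8T^R+\frac{8R^4}{N^2}\,T .
\]
In the last step we bounded $|p_i|^2(|p_i|^2+T/N)$ by $2T^2$ if $|p_i|^2>R^2T/N$, and by $2R^4T^2/N^2$ otherwise. This proves (ii).
\end{proof}

\section{One-body inequalities}\label{s3}

For $u\in L^2(\R^2)$, let $u_{>R}$ and $u_{\le R}$ be the parts of $u$ with frequencies $|p|>R$ and $|p|\le R$. Recall from \cite{W} that $\|\nabla Q\|_2^2=M$, $\|Q\|_4^4=2M$ and
\begin{equation}\label{GN}
\|u\|_4^4\le\frac2M\|u\|_2^2\|\nabla u\|_2^2 .
\end{equation}
We shall use the stability theorem of Carlen, Frank and Lieb \cite{CFL} in the following case. There exists $c>0$ such that every real $v\in H^1(\R^2)$ with $\|v\|_2=1$ satisfies
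\begin{equation}\label{CFL}
\|\nabla v\|_2^2-\|v\|_4^2\ge-\frac1{2M}+c\inf_{\phi\in\mathcal M}\|v-\phi\|_{H^1}^2 .
\end{equation}
Here $\mathcal M$ is the set of minimizers of the left hand side. Up to sign, it consists of the translates of one normalized dilate of $Q$.

The first lemma is the known analyticity of $Q$ (compare \cite{BoL}); we include the short proof.

\begin{lemma}\label{decay}
For all $R>0$, $\|Q_{>R}\|_{H^1}\le Ce^{-cR}$.
\end{lemma}

\begin{proof}
The function $Q$ belongs to the Schwartz class, and \eqref{Q} gives $|p||\hat Q|\le|\hat Q|*|\hat Q|*|\hat Q|$. Hence $b_n:=\frac1{n!}\int|p|^n|\hat Q|\,dp$ satisfies
\[
(n+1)b_{n+1}\le\sum_{i+j+l=n}b_ib_jb_l .
\]
By induction, $b_n$ is at most the $n$-th Taylor coefficient of the solution $b_0(1-2b_0^2s)^{-1/2}$ of $y'=y^3$. Thus $e^{c|p|}\hat Q\in L^1$ for some $c>0$. Since $\hat Q$ is bounded, the claim follows.
\end{proof}

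\begin{lemma}\label{GNrem}
There exists $c_1\in(0,\frac1{2M}]$ such that, for every $R>0$ and every real $u\in H^1(\R^2)$ with $\|u\|_2=1$ and $K:=\|\nabla u\|_2^2$,
\[
\frac12\|u\|_4^4\le\frac KM-2c_1\|\nabla u_{>R}\|_2^2+CKe^{-cR/\sqrt K}.
\]
\end{lemma}

\begin{proof}
Let $s^2=(2MK)^{-1}$ and $v=s\,u(s\,\cdot)$. Put $r=M\|u\|_4^4/(2K)$, so that $r\le1$ by \eqref{GN}. Then $\|\nabla v\|_2^2=\frac1{2M}$ and $\|v\|_4^2=\sqrt r/M$. If $d$ is the $H^1$ distance from $v$ to $\mathcal M$, then \eqref{CFL} yields $1-r\ge1-\sqrt r\ge cd^2$. By Lemma \ref{decay},
\[
s^2\|\nabla u_{>R}\|_2^2=\|\nabla v_{>sR}\|_2^2\le2d^2+Ce^{-csR}.
\]
Since $\frac KM-\frac12\|u\|_4^4=\frac KM(1-r)$, the two inequalities give the result.
\end{proof}

Let $\Lambda:=e\sqrt N$. If $\hat f$ is supported in $\{|p|\le\Lambda\}$, the Schwarz inequality gives
\begin{equation}\label{sup}
\|f\|_\infty^2\le\frac{\log(1+\Lambda^2)}{4\pi}\,\|f\|_{H^1}^2\le L\|f\|_{H^1}^2 .
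\end{equation}
The next lemma bounds a Schr\"odinger operator from below by a norm of its potential which gives little weight to high frequencies.

\begin{lemma}\label{onebody}
Let $C_1>0$. There exist $C_2,C_3>0$ such that the following holds for large $N$. Put $R=C_3L^{3/2}$ and
\[
m(k)=\begin{cases}1&(|k|\le2R),\\ C_2L^2|k|^{-2}&(2R<|k|\le2\Lambda),\\0&(|k|>2\Lambda).\end{cases}
\]
Then $0\le m\le1$ and $\int m\,dk\le CL^3$. Moreover, if $V\in L^2(\R^2)$ is real with $\|V\|_\infty\le C_1L$, and $\hat u\in L^2(\R^2)$ is supported in $\{|p|\le\Lambda\}$, then
\begin{equation}\label{ob}
\int V|u|^2dx\le\frac1M\|\nabla u\|_2^2-c_1\|\nabla u_{>R}\|_2^2+\Big(\frac12\int m|\hat V|^2dk+\frac1N\Big)\|u\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
For any fixed $C_2,C_3$, the bounds on $m$ hold when $N$ is large. Each term in \eqref{ob} is the sum of the corresponding terms for the real and imaginary parts of $u$. So we may assume that $u$ is real and $\|u\|_2=1$. Let $K=\|\nabla u\|_2^2$.

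\smallskip\noindent\textbf{Case 1}: $K\ge2MC_1L$. Since $c_1\le\frac1{2M}$, the right hand side of \eqref{ob} is at least $K/(2M)\ge\|V\|_\infty$.

\smallskip\noindent\textbf{Case 2}: $K<2MC_1L$. The Fourier transform of $\rho=u^2$ is supported in $\{|k|\le2\Lambda\}$. Hence
\begin{equation}\label{ob1}
\int V\rho\,dx\le\frac12\int m|\hat V|^2dk+\frac12\|u\|_4^4+\frac{\|\nabla\rho_{>2R}\|_2^2}{2C_2L^2}.
\end{equation}
The function $(u_{\le R})^2$ has no frequencies above $2R$, and $\rho-(u_{\le R})^2=u_{>R}(u+u_{\le R})$. Using \eqref{sup} and $R\ge1$, we get
\begin{align*}
\|\nabla\rho_{>2R}\|_2&\le\|\nabla u_{>R}\|_2\|u+u_{\le R}\|_\infty+\|u_{>R}\|_\infty\|\nabla(u+u_{\le R})\|_2\\
&\le C\sqrt{L(1+K)}\,\|\nabla u_{>R}\|_2\le CL\|\nabla u_{>R}\|_2,
\end{align*}
with $C$ depending only on $C_1$. Choose $C_2$ so that the last term in \eqref{ob1} is at most $c_1\|\nabla u_{>R}\|_2^2$. Since $K<2MC_1L$, we can choose $C_3$ so that the last term in Lemma \ref{GNrem} is at most $1/N$. Then \eqref{ob} follows from \eqref{ob1} and Lemma \ref{GNrem}.
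\end{proof}

\section{A many-body Gagliardo--Nirenberg inequality}\label{s4}

The goal of this section is a sharp upper bound on $\kappa_N$. We first treat functions living at a single scale.

\begin{proposition}\label{onescale}
There exist $c_0,C_3>0$ such that the following holds for large $N$, with $R=C_3L^{3/2}$. Let $\Psi\in L^2(\R^{2N})$ be symmetric, non-negative and supported in $\{b\le T\le e^2b\}$ for some $b>0$. Then
\begin{equation}\label{os}
\sum_\sigma\|\gamma_\sigma\Psi\|_2^2\le\Big(\frac NM+CL^3\Big)\int T\Psi^2dp-c_0N\int T^R\Psi^2dp .
\end{equation}
\end{proposition}

\begin{proof}
All three terms are multiplied by $e^{2\theta}$ when $\Psi$ is replaced by $\Psi^\theta$. So we may take $b=N$ and $\|\Psi\|_2=1$. Then $|p_j|\le\Lambda$ on the support of $\Psi$. Let $\psi$ be the inverse Fourier transform of $\Psi$, and let $\mathbb P$ and $\E$ refer to the probability density $|\psi|^2$. We proceed in three steps.

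\smallskip\noindent\textbf{Step 1}. We write the trace as a potential energy. Let
\[
S(k):=\E\,e^{ik\cdot(x_1-x_2)}=\int\Psi(p_1-k,p_2+k,p_3,\dots,p_N)\,\Psi(p)\,dp .
\]
Then $S\ge0$, $S(k)=0$ for $|k|>2\Lambda$, and
\[
D:=\|\gamma_{\{1,2\}}\Psi\|_2^2=\frac1{4\pi^2}\int S\,dk<\infty .
\]
Fix a real even Schwartz function $w_0$ with $\hat w_0=1/(2\pi)$ on $\{|k|\le2e\}$. For given $x_2,\dots,x_N$, define
\[
V(x)=\frac N{N-1}\sum_{j=2}^Nw_0\big(\sqrt N(x-x_j)\big).
\]
For $|k|\le2\Lambda$ we have $2\pi\hat V(k)=\frac1{N-1}\sum_{j\ge2}e^{-ik\cdot x_j}$. By symmetry, it follows that
\begin{equation}\label{EV}
\E\,V(x_1)=D,\qquad
4\pi^2\,\E|\hat V(k)|^2=\frac1{N-1}+\frac{N-2}{N-1}S(k)\quad(|k|\le2\Lambda).
\end{equation}

\smallskip\noindent\textbf{Step 2}. We show that $\|V\|_\infty\le C_1L$ with high probability. Tile $\R^2$ with squares $\Box$ of area $1/N$, and let $n=\lceil100L\rceil$. By \eqref{sup}, the inequality $\one_\Box\le\frac LN(1-\Delta)$ holds in the sense of forms on functions with frequencies in $\{|p|\le\Lambda\}$. Applying it in the variables $x_2,\dots,x_{n+1}$, we get
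\[
\mathbb P(x_1,\dots,x_{n+1}\in\Box)\le\Big(\frac LN\Big)^n\Big\langle\psi,\one_\Box(x_1)\prod_{j=2}^{n+1}(1-\Delta_{x_j})\psi\Big\rangle .
\]
By symmetry and Maclaurin's inequality for elementary symmetric means,
\[
\int\prod_{j=2}^{n+1}(1+|p_j|^2)\,\Psi^2dp\le\int\Big(1+\frac TN\Big)^n\Psi^2dp\le9^n .
\]
We sum over the squares and over the choices of $n+1$ particles. The probability that some square contains more than $n$ of the points $x_2,\dots,x_N$ is then at most
\[
\binom N{n+1}\Big(\frac{9L}N\Big)^n\le N\Big(\frac{9eL}n\Big)^n\le Ne^{-n}\le N^{-99}.
\]
Outside this event, the decay of $w_0$ gives $\|V\|_\infty\le C_1L$, with $C_1$ depending only on $w_0$. In any case $\|V\|_\infty\le CN$.

\smallskip\noindent\textbf{Step 3}. Let $R$ and $m$ be given by Lemma \ref{onebody} for this $C_1$, and set
\[
K=\int|p_1|^2\Psi^2dp,\qquad K_R=\int_{\{|p_1|>R\}}|p_1|^2\Psi^2dp .
\]
We apply \eqref{ob} to $u=\psi(\cdot,x_2,\dots,x_N)$ outside the event of Step 2. On that event we use $\|V\|_\infty\le CN$ and the fact that the right hand side of \eqref{ob} is non-negative. Integrating over $x_2,\dots,x_N$, we obtain
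\[
D\le\frac KM-c_1K_R+\frac12\,\E\int m|\hat V|^2dk+\frac CN .
\]
Since $0\le m\le1$ and $S\ge0$, \eqref{EV} gives
\[
\E\int m|\hat V|^2dk\le\frac{CL^3}N+D .
\]
Therefore
\[
D\le\frac{2K}M-2c_1K_R+\frac{CL^3}N .
\]
Because $T\ge N$ on the support of $\Psi$, we have $NK=\int T\Psi^2dp\ge N$ and $NK_R\ge\int T^R\Psi^2dp$. Multiplying by $\binom N2$, we arrive at \eqref{os} with $c_0=c_1/2$.
\end{proof}

Next we sum over the scales. The last term in \eqref{os} absorbs the localization error.

\begin{proposition}\label{kappa}
For all $N\ge2$, $\kappa_N\le N/M+CL^3$.
\end{proposition}

\begin{proof}
By Lemma \ref{trace}-(i), we may assume that $N$ is large. Let $\Psi\ge0$ be symmetric with $\int T\Psi^2dp=1$. Put $\zeta(s)=\cos(\pi s/2)\one\{|s|\le1\}$ and $\zeta_n=\zeta(\log T-n)$ for $n\in\mathbb Z$, so that $\sum_n\zeta_n^2=1$. Since $\chi_\sigma\le1$, Proposition \ref{onescale} applied to each $\zeta_n\Psi$ gives
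\begin{equation}\label{sum}
\sum_nW(\zeta_n\Psi)\le\frac NM+CL^3-c_0N\int T^R\Psi^2dp .
\end{equation}

Fix $\sigma$ and consider two points $(k,z)$ and $(k',z)$ with the same $z=z_\sigma$. A prime will denote evaluation at the second point. We have $|\log(T/T')|\le\log(T/T_\sigma)+\log(T'/T_\sigma)$ and $\min\{1,\log^2(T/T_\sigma)\}\le C\varepsilon_\sigma$. Hence
\[
0\le1-\sum_n\zeta_n\zeta_n'=\frac12\sum_n(\zeta_n-\zeta_n')^2\le C\min\{1,\log^2(T/T')\}\le C(\varepsilon_\sigma+\varepsilon_\sigma').
\]
Multiply by $\chi_\sigma\Psi\,\chi_\sigma'\Psi'$, integrate in $k,k',z$ and sum over $\sigma$. By the Schwarz inequality, Lemma \ref{trace} and Young's inequality,
\begin{align*}
W(\Psi)-\sum_nW(\zeta_n\Psi)
&\le C\sum_\sigma\big\langle\gamma_\sigma(\chi_\sigma\Psi),\gamma_\sigma(\chi_\sigma\varepsilon_\sigma\Psi)\big\rangle\\
&\le C\sqrt{NL}\,\Big(\int T^R\Psi^2dp+\frac{R^4}{N^2}\Big)^{1/2}\\
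&\le c_0N\int T^R\Psi^2dp+c_0\frac{R^4}N+CL .
\end{align*}
Since $R^4/N$ is bounded, adding \eqref{sum} completes the proof.
\end{proof}

\section{Estimates of the ground state energy}\label{s5}

We first compare $\Gamma_\lambda$ with $\kappa_N$.

\begin{proposition}\label{lower}
For every charge $q$ and every $\lambda>0$,
\[
\Gamma_\lambda(q)\ge\Big(\frac1{8\pi}\log\frac\lambda B-\kappa_N-1\Big)\|q\|^2 .
\]
\end{proposition}

\begin{proof}
Replacing $q_\sigma$ by $|q_\sigma|$ does not increase $\Gamma_\lambda$, so let $q_\sigma\ge0$. The first sum in \eqref{Gamma} is at least $\frac1{8\pi}\log(\lambda/B)\|q\|^2$. Let $J=\frac1{2\pi}\sum_\sigma\chi_\sigma q_\sigma$. Since $1\le\chi_\sigma\chi_\tau+(1-\chi_\sigma)+(1-\chi_\tau)$, we have
\[
\frac1{4\pi^2}\sum_{\sigma\ne\tau}\int\frac{q_\sigma q_\tau}{T+\lambda}\,dp
\le\int\frac{J^2}T\,dp+\frac1{2\pi^2}\sum_{\sigma\ne\tau}\int(1-\chi_\sigma)\frac{q_\sigma q_\tau}T\,dp=:({\rm I})+({\rm II}).
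\]

The term (I) is finite because $\int\chi_\sigma T^{-1}dk_\sigma=2\pi L$. The function $\Psi=J/T$ is symmetric and non-negative, and $\int T\Psi^2dp=({\rm I})$. Hence
\[
({\rm I})=\sum_\sigma\big\langle q_\sigma,\gamma_\sigma(\chi_\sigma\Psi)\big\rangle\le\|q\|\,W(\Psi)^{1/2}\le\|q\|\,\kappa_N^{1/2}\,({\rm I})^{1/2},
\]
that is, $({\rm I})\le\kappa_N\|q\|^2$.

For (II), fix $\sigma\ne\tau$ and introduce coordinates $(a,b,y)$ with $a,b\in\R^2$ as follows.
\begin{itemize}
\item If $\sigma\cap\tau=\emptyset$, let $a=k_\sigma$ and $b=k_\tau$, and let $y$ consist of $P_\sigma$, $P_\tau$ and the remaining momenta.
\item If $\sigma=\{i,j\}$ and $\tau=\{i,l\}$, let $a=p_j$ and $b=p_l$, and let $y$ consist of $p_i+p_j+p_l$ and the remaining momenta.
\end{itemize}
In both cases $q_\sigma$ is a function of $(b,y)$, $q_\tau$ is a function of $(a,y)$, and all changes of variables have unit Jacobian. Moreover $|a|^2\le T$ and $|b|^2\le T_\sigma$. Where $\chi_\sigma=0$, \eqref{fast} gives $|b|\le\delta|a|$ with $\delta=\sqrt8\,N^{-2}$. Identify $\R^2$ with $\mathbb C$ and substitute $b=sa$. Then
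\begin{align*}
\int(1-\chi_\sigma)\frac{q_\sigma q_\tau}T\,dp
&\le\int_{\{|s|\le\delta\}}\iint q_\sigma(sa,y)\,q_\tau(a,y)\,da\,dy\,ds\\
&\le\|q_\sigma\|_2\|q_\tau\|_2\int_{\{|s|\le\delta\}}\frac{ds}{|s|}=2\pi\delta\,\|q_\sigma\|_2\|q_\tau\|_2 .
\end{align*}
There are fewer than $N^2/2$ pairs, so $({\rm II})\le\frac{\sqrt8}{2\pi}\|q\|^2\le\|q\|^2$. This concludes the proof.
\end{proof}

For the opposite bound we use a charge built from $Q$. Fix a smooth radial function $\eta$ with $0\le\eta\le1$, equal to $1$ for $|p|\le1/2$ and to $0$ for $|p|\ge1$. Let $f$ be the $L^2$ normalization of $\eta(p/\sqrt N)|\hat Q(p)|$, and set
\begin{equation}\label{trial}
\Psi_0=\prod_{j=1}^Nf(p_j),\qquad q_\sigma=\gamma_\sigma\Psi_0=\frac1{2\pi}(f*f)(P_\sigma)\prod_{l\notin\sigma}f(p_l).
\end{equation}

\begin{proposition}\label{upper}
There exists $C_4>0$ such that, for all $N\ge2$, the charge \eqref{trial} satisfies $\Gamma_1(q)<0$ when $B=B_N:=C_4Ne^{-c_*N}$.
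\end{proposition}

\begin{proof}
Let $\hat u=f$. Replacing a Fourier transform by its modulus preserves the $L^2$ and $H^1$ norms and does not decrease the $L^4$ norm. So Lemma \ref{decay} gives
\[
\|u\|_4^4\ge\frac2M-\frac CN,\qquad\|\nabla u\|_2^2\le1+\frac CN .
\]
Also $\|q\|^2=\binom N2\|u\|_4^4$ and $\int T\Psi_0^2\,dp=N\|\nabla u\|_2^2$.

Put $J=\frac1{2\pi}\sum_\sigma\one\{|k_\sigma|^2\le N\}q_\sigma$. Since $q_\sigma\ge0$, inserting these cut-offs in the second sum of \eqref{Gamma} increases $\Gamma_1(q)$. Adding and subtracting the terms with $\sigma=\tau$, we find
\[
\Gamma_1(q)\le\frac1{8\pi}\sum_\sigma\int\log\frac{2N+T_\sigma+1}B\,q_\sigma^2\,dz_\sigma-\int\frac{J^2}{T+1}\,dp .
\]
The mean of $T_\sigma$ with respect to the probability density $q_\sigma^2/\|q_\sigma\|_2^2$ is at most $2N+N\|\nabla u\|_2^2$. By Jensen's inequality, the first term is at most $\frac1{8\pi}\log(CN/B)\|q\|^2$.

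On the support of $\Psi_0$ we have $|k_\sigma|^2\le N$ for all $\sigma$, so $\int J\Psi_0\,dp=\|q\|^2$. The Schwarz inequality then gives
\[
\int\frac{J^2}{T+1}\,dp\ge\frac{\|q\|^4}{N\|\nabla u\|_2^2+1}\ge\Big(\frac NM-C\Big)\|q\|^2 .
\]
Thus $8\pi\Gamma_1(q)\le\big(\log(CN/B)-c_*N+C\big)\|q\|^2$. This is negative for $B=B_N$ if $C_4$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{kappa} and \ref{lower}, $\Gamma_\lambda\ge0$ as soon as $\log(\lambda/B)\ge c_*N+CL^3$. Together with \eqref{criterion}, this gives the upper bound on $-E_N/B$. By Proposition \ref{upper} and \eqref{criterion}, $E_N(B_N)<-1$. Hence \eqref{scaling} yields $-E_N/B>1/B_N$, which is the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Here the constants may depend on $t$, $B$ and $\varphi$, and $N$ is large. The scalar product is at most $\|\varphi\|_2^{2N}e^{t|E_N|}$, so the upper bound follows from Theorem \ref{main}. For the lower bound we may assume, after a translation, that $\varphi\ge c$ on a disc $U$ centred at the origin.

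\smallskip\noindent\textbf{Step 1}. We construct a concentrated state of low energy. Let $\Theta=\cG_1q$ with $q$ as in \eqref{trial}. The function $f$ is bounded in $L^1\cap H^1$ uniformly in $N$, so $\|q_\sigma\|_{H^1}^2\le CN$. Since $\int(2|k|^2+1)^{-3/2}dk<\infty$ and $|\nabla T|\le T+1$, it follows that
\[
\|T^{1/4}\Theta\|_2+\|\nabla\Theta\|_2\le N^C .
\]
On the support of $\Psi_0$ we have $T\le N^2$. Hence $\|\Theta\|_2\ge\langle\Theta,\Psi_0\rangle\ge\|q\|^2/(1+N^2)\ge c$. By Proposition \ref{upper} and \eqref{form}, $\cF_{B_N}(\Theta)<-\|\Theta\|_2^2$.

Now let $\lambda=B/B_N$, dilate $\Theta$ as in \eqref{scaling} with $e^{2\theta}=\lambda$, and normalize. In position space we obtain a function $\psi$ with $\|\psi\|_2=1$, energy less than $-\lambda$, and
\[
\|T^{1/4}\hat\psi\|_2\le N^C\lambda^{1/4},\qquad\||x|\psi\|_2\le N^C\lambda^{-1/2}.
\]
Let $\Pi$ be the spectral projection of $H_N$ onto $(-\infty,-\lambda/2]$. Then $-\lambda>E_N\|\Pi\psi\|_2^2-\lambda/2$. By Theorem \ref{main},
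\[
\|\Pi\psi\|_2^2\ge\frac{\lambda}{2|E_N|}\ge e^{-CL^3}.
\]

\smallskip\noindent\textbf{Step 2}. We compare $\psi$ with $\varphi^{\otimes N}$. Let $\psi_1$ be obtained from $\psi$ by keeping the frequencies with $T\le\lambda e^{4N}$ and then multiplying by $\one_{U^N}$. By Step 1,
\[
\|\psi-\psi_1\|_2\le N^C\big(e^{-N}+\lambda^{-1/2}\big)\le e^{-N/2},
\]
so that $\|\Pi\psi_1\|_2\ge e^{-N}$. The Schwarz inequality in momentum space gives $\|\psi_1\|_\infty\le e^{CN^2}$, and hence $|\psi_1|\le e^{CN^2}\varphi^{\otimes N}$. Since $e^{-tH_N}$ preserves positivity,
\[
\big\langle\varphi^{\otimes N},e^{-tH_N}\varphi^{\otimes N}\big\rangle\ge e^{-CN^2}\big\langle\psi_1,e^{-tH_N}\psi_1\big\rangle\ge e^{t\lambda/2-CN^2}.
\]
As $\log\lambda=c_*N+O(L)$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCT} R. Adami, F. Boni, R. Carlone, L. Tentarelli, \emph{Ground states for the planar NLSE with a point defect as minimizers of the constrained energy}, Calc. Var. Partial Differential Equations 61 (2022).

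\bibitem{AGHH} S. Albeverio, F. Gesztesy, R. H{\o}egh-Krohn, H. Holden, \emph{Solvable Models in Quantum Mechanics}, 2nd ed., AMS Chelsea, 2005.

\bibitem{BP} B. Bazak, D. S. Petrov, \emph{Energy of $N$ two-dimensional bosons with zero-range interactions}, New J. Phys. 20 (2018), 023045.

\bibitem{BoL} J. L. Bona, Y. A. Li, \emph{Decay and analyticity of solitary waves}, J. Math. Pures Appl. 76 (1997), 377--430.

\bibitem{CSZ} F. Caravenna, R. Sun, N. Zygouras, \emph{The critical 2d stochastic heat flow}, Invent. Math. 233 (2023), 325--460.

\bibitem{CFL} E. A. Carlen, R. L. Frank, E. H. Lieb, \emph{Stability estimates for the lowest eigenvalue of a Schr\"odinger operator}, Geom. Funct. Anal. 24 (2014), 63--84.

\bibitem{DFT} G. F. Dell'Antonio, R. Figari, A. Teta, \emph{Hamiltonians for systems of $N$ particles interacting through point interactions}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994), 253--290.

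\bibitem{DR} J. Dimock, S. G. Rajeev, \emph{Multi-particle Schr\"odinger operators with point interactions in the plane}, J. Phys. A 37 (2004), 9157--9173.

\bibitem{FGI} N. Fukaya, V. Georgiev, M. Ikeda, \emph{On stability and instability of standing waves for 2d-nonlinear Schr\"odinger equations with point interaction}, J. Differential Equations 321 (2022), 258--295.

\bibitem{GN} S. Ganguly, K. Nam, \emph{Sharp moment and upper tail asymptotics for the critical 2d stochastic heat flow}, preprint (2025).

\bibitem{GH} M. Griesemer, M. Hofacker, \emph{From short-range to contact interactions in two-dimensional many-body quantum systems}, Ann. Henri Poincar\'e 23 (2022), 2769--2818.

\bibitem{GQT} Y. Gu, J. Quastel, L.-C. Tsai, \emph{Moments of the 2D SHE at criticality}, Probab. Math. Phys. 2 (2021), 179--219.

\bibitem{HS} H.-W. Hammer, D. T. Son, \emph{Universal properties of two-dimensional boson droplets}, Phys. Rev. Lett. 93 (2004), 250408.

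\bibitem{JV} L. Junge, F. L. A. Visconti, \emph{Derivation of Hartree theory for two-dimensional attractive Bose gases in almost Gross--Pitaevskii regime}, preprint (2025).

\bibitem{K} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{LL} J.-M. L\'evy-Leblond, \emph{Nonsaturation of gravitational forces}, J. Math. Phys. 10 (1969), 806--812.

\bibitem{L} M. Lewin, \emph{Mean-field limit of Bose systems: rigorous results}, arXiv:1510.04407.

\bibitem{LNR} M. Lewin, P. T. Nam, N. Rougerie, \emph{A note on 2D focusing many-boson systems}, Proc. Amer. Math. Soc. 145 (2017), 2441--2454.

\bibitem{NR} P. T. Nam, N. Rougerie, \emph{Improved stability for 2D attractive Bose gases}, J. Math. Phys. 61 (2020), 021901.

\bibitem{PW} A. Pomponio, T. Watanabe, \emph{Nonlinear scalar field equation with point interaction}, arXiv:2410.00189.

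\bibitem{PW2} A. Pomponio, T. Watanabe, \emph{Ground state solutions of nonlinear Schr\"odinger equations with point interaction under the effect of general nonlinearities}, arXiv:2612.10876.

\bibitem{R} S. G. Rajeev, \emph{A condensation of interacting bosons in two dimensional space}, arXiv:hep-th/9905120.

\bibitem{W} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.

\end{thebibliography}

\end{document}
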